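# Residual spectrum of classical groups and archimedean intertwining operators

Claude

*Autonomous unpublished manuscript*

**Abstract.** Starting from Arthur's classification, we give a necessary and sufficient condition for a representation of a split symplectic or odd orthogonal group over a number field to occur in the residual spectrum. It consists of the non-vanishing of certain central $L$-values and of one local condition at each place. C. Moeglin had obtained such a criterion for representations with cohomology at infinity. We make no assumption at infinity. The main step is to show that intertwining operators normalized by the Arthur parameter are holomorphic in the right half-plane for real and complex Arthur packets.

&nbsp;

Let $k$ be a number field and $\mathbb A$ its ring of adeles. We write $G_n$ for $Sp_{2n}$ or for the split group $SO_{2n+1}$, the type being fixed throughout.

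J. Arthur has decomposed the discrete spectrum of $G_n$ according to parameters $\psi$, which are finite sets of pairs $(\rho,b)$ [A]. His theorem does not say which representations are cuspidal and which are residual. For $GL_n$ this question was answered by Moeglin and Waldspurger [MW1]. For classical groups, the contribution of the Borel subgroup was studied by Moeglin [M1] and Kim [Ki]. Its spherical part is treated for all split groups in [DHO, KO, He].

For arbitrary cuspidal support, Moeglin formulated conjectures in [M2]. In [M3, M4, M5] she developed the $p$-adic theory they require, and obtained necessary and sufficient conditions for representations with cohomology at infinity, under a multiplicity one hypothesis. The obstacle to the general case is the behaviour of intertwining operators on archimedean Arthur packets. To our knowledge their holomorphy was available only in special cases, such as the cohomological one and that of generic parameters [JZ].

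We remove these restrictions. Theorem **2.2** gives holomorphy at the archimedean places. Theorem **3.6** then states that a representation $\pi$ with parameter $\psi$ is residual exactly when some $(\rho,b)\in\psi$ with $b\ge2$ has two properties. First, $L(\frac12,\rho\times\rho')\ne0$ for all $(\rho',b-1)\in\psi$. Second, $\pi$ lies, at every place, in the image of a normalized operator coming from the parameter in which $b$ is lowered by $2$.

One step of the method can be phrased in terms of V. Heiermann's decomposition [H]. He writes the category of representations of a $p$-adic classical group with given inertial parameter as a tensor product, with one factor for each constituent of that parameter. The factor is of classical type if the inertial class of the constituent is self-dual, and of general linear type otherwise. We show that a cuspidal representation which lies apart in factors of general linear type, at one place, produces no pole of Eisenstein series. An archimedean operator does not depend on what happens at auxiliary primes. So we globalize it and twist the inducing representation into such factors. An archimedean pole would then force central $L$-values to vanish for all these twists, contradicting a theorem of Rohrlich.

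Removing poles by highly ramified twists is a device of Kim and Shahidi [KS]. Playing archimedean poles against non-vanishing twists goes back to Luo, Rudnick and Sarnak [LRS]. The normalization, the form of the answer and the use of segments in constant terms are Moeglin's.

Section **1.** collects the results we use and a lemma on constant terms. Section **2.** proves the holomorphy. In section **3.** we analyse constant terms one cuspidal line at a time, and reach the description of the residual spectrum in **3.6**. Annex **A** contains an inner product formula needed there.

Our theorems depend on [A], which in turn still relies on the twisted weighted fundamental lemma (see [AGIKMS]). The local condition is expressed, as in [M5], by images of operators. We do not compute the archimedean images in terms of parameters, and we do not treat even orthogonal or unitary groups.

&nbsp;

**1.** Induction and constant terms are normalized. Induction is written $\times$, $\rtimes$ locally and $I(\cdot)$ globally, and $|\cdot|$ is the absolute value of the determinant. A *cuspidal* $\rho$ is a unitary cuspidal automorphic representation of some $GL_{d_\rho}(\mathbb A)$. The *segment* $\rho[x,x']$ is the sequence $(\rho|\cdot|^x,\rho|\cdot|^{x+1},\dots,\rho|\cdot|^{x'})$, and its dual is $\rho^\vee[-x',-x]$. We write $\tau(\rho,b)$ for the Speh representation attached to the centred segment of length $b$. We use the same notation locally, with a unitary discrete series $\delta$ in place of $\rho$.

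**1.1** A *discrete parameter* $\psi$ of $G_n$ is a set of *blocks* $(\rho,b)$, with $\rho$ self-dual cuspidal. Each $\rho\boxtimes S_b$ has the type (orthogonal or symplectic) of the dual group. Their sum has the dimension and the determinant of its standard representation.

The *support* $|\psi|$ is the multiset sum of the segments $\rho[\frac{1-b}2,\frac{b-1}2]$. A sum of centred segments determines its summands: the number of blocks $(\rho,2x+1)$ is the multiplicity of $\rho|\cdot|^x$ minus that of $\rho|\cdot|^{x+1}$.

A local parameter has *good parity* if it is a sum of terms $\delta\boxtimes S_b$, with $\delta$ self-dual, all of the type of the dual group.

**Theorem:** [A, 1.5 and 2.4] *1) The space of square-integrable automorphic forms on $G_n$ is a direct sum of spaces $\mathcal A^2_\psi$. The Satake parameters on $\mathcal A^2_\psi$ are those of $|\psi|$.*

*2) Choose $\pi_v$ in the local packets $\Pi_{\psi_v}$, unramified for almost all $v$. If the product of their quadratic characters $\langle\cdot,\pi_v\rangle$ is Arthur's character $\varepsilon_\psi$, then $\otimes\pi_v$ occurs in $\mathcal A^2_\psi$. The character $\varepsilon_\psi$ is trivial if $\varepsilon(\frac12,\rho\times\rho')=1$ for all $\rho,\rho'$ of opposite types occurring in $\psi$.*

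*3) Each local component of a representation in $\mathcal A^2_\psi$ is a subquotient of*
$$\tau(\delta_1,b_1)|\cdot|^{x_1}\times\dots\times\tau(\delta_r,b_r)|\cdot|^{x_r}\rtimes\pi_0,\qquad |x_j|<\tfrac12, \tag{1}$$
*where $\pi_0$ lies in the packet of a parameter of good parity. The parameter $\psi_v$ is the sum of that parameter, the $\delta_j|\cdot|^{x_j}\boxtimes S_{b_j}$ and their duals.*

Members of an archimedean packet have the infinitesimal character of the parameter. For a $p$-adic packet of good parity, the general linear part of the cuspidal support consists of real twists of self-dual representations [M4].

**1.2** Let $\Xi$ be $\wedge^2$ for symplectic groups and $\mathrm{Sym}^2$ for orthogonal groups. For a local or global parameter $\psi=\oplus\,\rho'\boxtimes S_{b'}$, put
$$r(s,\rho,\psi)=\frac{L(2s,\rho,\Xi)}{L(2s+1,\rho,\Xi)}\prod_{(\rho',b')}\frac{L(s-\frac{b'-1}2,\rho\times\rho')}{L(s+\frac{b'+1}2,\rho\times\rho')}.$$
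Locally, let $M(s):\rho|\cdot|^s\rtimes\pi\to\rho^\vee|\cdot|^{-s}\rtimes\pi$ be the standard operator, and put $N(s)=r(s,\rho,\psi)^{-1}M(s)$. We omit $\varepsilon$-factors, which affect neither poles nor images. For general linear groups we normalize by $L(s,\tau\times\tau'^\vee)/L(s+1,\tau\times\tau'^\vee)$.

These operators are compatible with subquotients and with factorization along reduced decompositions, and they fix spherical vectors. Globally, $M(s)=r(s)\bigotimes_vN_v(s)$.

Global $L$-functions are the complete ones. At points of $\frac12\mathbb Z$, the function $L(s,\rho\times\rho')$ can vanish only at $\frac12$. It has a pole only if $\rho'=\rho^\vee$ and $s\in\{0,1\}$, and this pole is simple. The function $L(s,\rho,\Xi)$ is finite and non-zero at integers $>1$, and does not vanish at $1$. For self-dual $\rho$, it has a simple pole at $1$ exactly when $(\rho,2)$ has the type of the dual group [JS, Sh].

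**1.3 Theorem:** *(i)* [M4] *Over a $p$-adic field, let $\psi$ have good parity, let $\pi\in\Pi_\psi$, and let $\delta$ be a self-dual discrete series. Then $N(s)$ on $\delta|\cdot|^s\rtimes\pi$ is holomorphic at every real $s>0$.*

*(ii)* [MW1, I.6.3 and I.10] *Over any local field of characteristic $0$, the normalized operator on $\tau(\delta,b)|\cdot|^s\times\tau(\delta',b')$ is holomorphic for $\mathrm{Re}\,s\ge0$.*

*Remark:* The operator in (ii) is the restriction of a product of operators between twisted discrete series. Their poles have real part in $\frac12\mathbb Z$. So (ii) holds for $\mathrm{Re}\,s>-\frac12$.

**1.4** *Definition:* A *letter* is a representation $\rho|\cdot|^x$ with $\rho$ cuspidal and $x$ real. Its *degree* is $d_\rho$ and its *weight* is $d_\rho x$.

A sequence of letters $(\lambda_1,\dots,\lambda_r)$ is a *word* of an automorphic form $\phi$ on $G_n$ if the cuspidal part of some constant term of $\phi$ has a non-zero component of type $\lambda_1\otimes\dots\otimes\lambda_r\otimes\sigma$. Here $\sigma$ is cuspidal on a smaller group $G_{n'}$, and polynomial factors are allowed. A *prefix* is a non-empty initial part of a word. Degrees and weights add, and the *mean* is the weight divided by the degree. The same definitions apply on $GL_m$.

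Let $P_m$ be the standard parabolic subgroup with Levi subgroup $GL_m\times G_{n-m}$. Restrict the constant terms along $P_m$ of the translates of $\phi$ to this Levi subgroup, and fix one of the two variables. This gives forms on $GL_m$ and on $G_{n-m}$, the *first* and *second coefficients* of $\phi$. The words of the first coefficients are the prefixes of degree $m$ of the words of $\phi$.

We use the following facts [MW2, I.3.7 and I.4.11; MW1].

- A non-zero form has a word, which is empty for a cusp form on $G_n$.
- A form on $G_n$ is square-integrable if and only if all its prefixes have negative weight.
- A form on $GL_m$ with central character is square-integrable modulo the centre if and only if each proper prefix has smaller mean than the whole word. It then lies in a sum of twisted Speh representations, each of which has a segment as its only word.

We may always assume that $\phi$ is a generalized eigenvector of the unramified Hecke operators. By [JS], the multiset formed by the letters of a word, their duals and the support of the parameter of $\sigma$ is then independent of the word. We call it the *support* of $\phi$. On $GL_m$ the support consists of the letters alone.

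**1.5** The next lemma is an elementary form of the Langlands classification of automorphic forms (compare [F]).

**Lemma:** *Let $\phi\ne0$ be a form on $GL_m$, or a form on $G_n$ that is not square-integrable. Let $a$ be the largest mean of a prefix. Then $\phi$ has a word $(\Delta_1,\dots,\Delta_r,w)$ in which the $\Delta_i$ are segments with means $a=a_1\ge\dots\ge a_r$.*

*On $GL_m$ the word $w$ is empty. On $G_n$ one has $a_r\ge0$, and $w$ is a word of a square-integrable form. The support of that form is the support of $\phi$ minus $\sum(\Delta_i+\Delta_i^\vee)$.*

*Proof:* Let $j$ be the least degree of a prefix of mean $a$. Take the component of mean $a$ of the constant term in degree $j$, and in it the coefficient of a monomial in the central variable. All proper prefixes of its first coefficients have mean $<a$, so these coefficients are square-integrable modulo the centre.

Project to one twisted Speh representation, with segment $\Delta_1$, and take a non-zero second coefficient $\phi'$. Then $(\Delta_1,w')$ is a word of $\phi$ for every word $w'$ of $\phi'$. By maximality of $a$, all prefixes of $\phi'$ have mean $\le a$. One concludes by induction. $\square$

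**1.6** Let $\tau=\tau(\rho,l)$, let $\pi$ be a space of square-integrable forms on $G_{n-ld_\rho}$, and let $f\in I(\tau\otimes\pi)$. Write $f_s$ for the associated section and $E(f,s)$ for the Eisenstein series.

Each constant term of $E(f,s)$ is a finite sum indexed by double cosets in the Weyl group. Each summand is an Eisenstein series on the Levi subgroup, applied to an intertwined constant term of $f_s$ [MW2, II.1.7; BL, §6].

Let $\Delta$ be the segment of $\tau|\cdot|^{s_0}$, with $s_0$ real. The words of the Laurent coefficients at $s_0$ therefore all arise as follows. One cuts $\Delta$ into two pieces $(A,B)$, and interleaves $A$, $B^\vee$ and a word $C$ of $\pi$, preserving the order of each. The arrangement $(\Delta,C)$ comes only from the trivial double coset. The corresponding summand is a constant term of $f_s$, and it has no pole.

&nbsp;

**2.** In this section we prove the holomorphy of the operators $N(s)$.

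**2.1** *Definition:* Over a $p$-adic field, let $\rho$ be a tempered representation of $GL_d$ and $\pi$ an irreducible representation of $G_n$. Let $\Sigma$ be the set of inertial classes in the cuspidal support of $\rho$. We call $\rho$ *separated* from $\pi$ if $\Sigma\cap\Sigma^\vee=\emptyset$ and no class in $\Sigma\cup\Sigma^\vee$ occurs in the general linear part of the cuspidal support of $\pi$.

The classes in $\Sigma$ then index factors of general linear type in the decomposition of [H, 1.8 and 3.5], and the general linear part of the cuspidal support of $\pi$ does not contribute to them. These factors carry an invariant: the sum of the weights of the members of the cuspidal support, taken in the classes $\Sigma$. It is well defined because $\Sigma\cap\Sigma^\vee=\emptyset$.

This invariant changes sign under Hermitian duality, so it vanishes on unitary representations. On every subquotient of $\rho|\cdot|^s\rtimes\pi$ it equals $d\,\mathrm{Re}\,s$.

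**Proposition:** *Let $\rho$ be cuspidal and let $\pi$ be a discrete automorphic representation of $G_n$. Suppose that, at some finite place $w$, the component $\rho_w$ is tempered and separated from $\pi_w$. Then $E(f,s)$ and $M(s)f$ are holomorphic at every $s_0>0$, for all $f\in I(\rho\otimes\pi)$.*

*Proof:* By separation, no letter of $\pi$ is a twist of $\rho$ or $\rho^\vee$, and $\rho^\vee$ is not a twist of $\rho$.

Let $\phi$ be a non-zero coefficient of the polar part of $E(f,s)$ at $s_0$. If $\phi$ is not square-integrable, then by **1.5** one of its words begins with a segment of mean $\ge0$. By **1.6**, this segment is $\rho|\cdot|^{s_0}$, or $\rho^\vee|\cdot|^{-s_0}$, or a prefix of a word of $\pi$. The last two have negative mean. The first comes only from $f_s$, which has no pole.

So $\phi$ is square-integrable and generates a unitary representation. Its constituents at $w$ have the cuspidal support of $\rho_w|\cdot|^{s_0}\rtimes\pi_w$, whose invariant is $d_\rho s_0\ne0$. This is a contradiction, and $E(f,s)$ is holomorphic at $s_0$.

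Finally, $M(s)f$ is the component of type $\rho^\vee|\cdot|^{-s}$ of its constant term along $P_{d_\rho}$. $\square$

**2.2** We shall use the following theorem of Rohrlich ([R]; see also [Ka, 13.5]). Let $g$ be a holomorphic newform of even weight and $S$ a finite set of primes. Then the central value of $L(s,g\otimes\chi)$ vanishes for only finitely many Dirichlet characters $\chi$ unramified outside $S$.

**Theorem:** *Let $F$ be $\mathbb R$ or $\mathbb C$. Let $\psi$ be a parameter of good parity for $G_n(F)$, let $\pi\in\Pi_\psi$, and let $\delta$ be a unitary discrete series of $GL_d(F)$. Then $N(s)$ on $\delta|\cdot|^s\rtimes\pi$ is holomorphic for $\mathrm{Re}\,s>0$.*

*Proof:* Suppose that $s_0$ is a pole with $\mathrm{Re}\,s_0>0$.

*1) Position of the pole.* We absorb a twist $|\cdot|^{it}$ into $s$. If $F=\mathbb C$, then $\delta=(z/|z|)^\kappa$. If $F=\mathbb R$, either the parameter of $\delta$ is induced from $(z/|z|)^\kappa$ with $\kappa\ge1$, or $\delta$ is $1$ or $\mathrm{sgn}$, in which case we put $\kappa=0$. Write $\psi=\oplus\,\delta_i\boxtimes S_{b_i}$ and define $\kappa_i$ in the same way.

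By good parity, the numbers $\frac12(\kappa_i+b_i-1)$ lie in one class $e+\mathbb Z$, with $e\in\{0,\frac12\}$. So do the coordinates of the infinitesimal character of $\pi$.

Embed $\pi$ in a principal series $\chi_1\times\dots\times\chi_n\rtimes1$. Then $M(s)$ is the restriction of a product of operators of two kinds.

- One is the operator on $\delta|\cdot|^s\rtimes1$. It is holomorphic for $\mathrm{Re}\,s>0$ because $\delta$ is tempered.
- The others exchange $\delta|\cdot|^s$ or its dual with some $\chi_j$. They are regular unless $s+\frac\kappa2\in e+\mathbb Z$.

As $r(s)^{-1}$ is holomorphic for $\mathrm{Re}\,s>0$, we get $s_0\in\frac12\mathbb Z$ and
$$s_0-\frac{b_i-1}2\equiv\frac{\kappa+\kappa_i}2\pmod{\mathbb Z}\quad\text{for all }i. \tag{2}$$

*2) A global parameter.* Fix an imaginary quadratic field $K$, with quadratic character $\omega$. For each integer $j$ there are infinitely many unitary Hecke characters $\theta$ of $K$ with $\theta_\infty=(z/|z|)^j$ whose restriction to the ideles of $\mathbb Q$ is $\omega^j$. For $j\ne0$, the automorphic induction $AI(\theta)$ is cuspidal and comes from a newform of weight $|j|+1$. It is symplectic for odd $j$ and orthogonal for even $j$.

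Put $k_0=\mathbb Q$ if $F=\mathbb R$, and $k_0=K$ if $F=\mathbb C$. Choose cuspidal $\rho$ and $\rho_i$ over $k_0$ with archimedean components $\delta$ and $\delta_i$, as follows.

- For $F=\mathbb R$, take quadratic Dirichlet characters or representations $AI(\theta)$.
- For $F=\mathbb C$, take $\rho=\theta$, and for the $\rho_i$ take quadratic Dirichlet characters composed with the norm.

We take the $\rho_i$ pairwise distinct, and the Dirichlet characters among them multiplicatively independent modulo $\omega$.

If $G_n$ is symplectic, the number of one-dimensional $\delta_i$ is odd. We then replace one of the corresponding $\rho_i$ by the product of the $(\det\rho_j)^{b_j}$ over all other indices. This character has the right archimedean component. It involves an even number of the independent characters, so it is still distinct from them. The blocks $(\rho_i,b_i)$ now form a discrete parameter.

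*3) A discrete representation.* Let $S$ be a finite set of primes containing all those at which $K$, $\rho$ or some $\rho_i$ ramifies. Choose a real quadratic field $k_1$ split at all primes of $S$, and put $k=k_0k_1$ for the rest of this proof. Since $k_1$ ramifies outside $S$, the base changes of $\rho$ and the $\rho_i$ to $k$ are cuspidal, and those of the $\rho_i$ remain distinct. Let $\Psi$ be the resulting parameter over $k$. We take the Whittaker datum obtained from one over $k_0$ by the trace.

Each place of $k_0$ above $S\cup\{\infty\}$ splits into two places of $k$. At these two places choose the same member of the local packet, namely $\pi$ at infinity. At every other place choose a member with trivial character that is unramified for a suitable hyperspecial subgroup. The product of the local characters is then trivial.

Local root numbers of symplectic representations are $\pm1$, and they equal $1$ at unramified places. The remaining ones occur here in equal pairs, so $\varepsilon_\Psi=1$. By **1.1**, our choices define a discrete automorphic representation $\Pi$.

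*4) The twist.* Replace $\rho$ by $\rho\otimes\chi$, where $\chi$ is an even Dirichlet character unramified outside $S$. This does not change the archimedean components.

Take $\chi^2$ of sufficiently large conductor at every prime of $S$, which leaves infinitely many choices. Then at every place $w$ above $S$, the component $\rho_w$ is separated from $\Pi_w$, and $r(s,\rho_w,\Psi_w)=1$.

Suppose that $\kappa+\kappa_i$ is odd. The function $L(s,\rho\times\rho_i)$ over $k$ is the product of the same function over $k_0$ and of its twist by the character of $k_1$. Moreover
$$AI(\theta)\otimes AI(\theta')=AI(\theta\theta')\boxplus AI(\theta\theta'^c),$$
where $c$ is the conjugation of $K$. Hence in all cases $L(s,\rho\times\rho_i)$ is a product of functions $L(s,g\otimes\chi)$, with $g$ in a fixed finite set of newforms of even weight. By Rohrlich's theorem we can choose $\chi$ so that none of these vanishes at the centre.

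By (2), the point $\frac12$ occurs in the numerator of $r(s_0,\rho,\Psi)$ only for indices with $\kappa+\kappa_i$ odd. The denominator is finite. By **1.2**, $r(s,\rho,\Psi)$ does not vanish at $s_0$.

*5) Conclusion.* We evaluate $M(s)=r(s)\bigotimes N_w(s)$ on a pure tensor. At both archimedean places, take a vector on which $N(s)$ has a pole at $s_0$. At the places above $S$ we have $N_w=M_w$, and we take a section supported in the open cell on which $M_w(s)$ does not vanish at $s_0$. Elsewhere take spherical vectors. Then $M(s)f$ has a pole at $s_0$, contrary to **2.1**. $\square$

**2.3 Corollary:** *Over any local field of characteristic $0$, let $\rho$ be irreducible, unitary and generic. Let $\pi$ be a subquotient of a representation (1), with the associated parameter. Then $N(s)$ on $\rho|\cdot|^s\rtimes\pi$ is holomorphic for $\mathrm{Re}\,s\ge\frac12$.*

*Proof:* We first claim that $N(s)$ on $\delta|\cdot|^s\rtimes\pi_0$ is holomorphic for $\mathrm{Re}\,s>0$, for every unitary discrete series $\delta$. In the archimedean case this is **2.2**. In the $p$-adic case, embed $\pi_0$ in a representation induced from its cuspidal support and argue as in step 1). At a pole, $\delta|\cdot|^s$ must be a real twist of a self-dual discrete series, and **1.3** (i) excludes this case.

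Now write $\rho$ as a product of representations $\delta'_i|\cdot|^{x'_i}$ with $|x'_i|<\frac12$. On the representation induced from (1), $N(s)$ is a product of operators of three kinds.

- Those of the claim, at $s+x'_i$, which has positive real part.
- Operators between $\delta'_i$ and $\delta'^\vee_j$, at $2s+x'_i+x'_j$, which has positive real part.
- Operators between $\delta'_i$ and $\tau(\delta_j,b_j)$ or its dual, at $s+x'_i\mp x_j$, which has real part $>-\frac12$.

The last two kinds are holomorphic by **1.3** (ii) and the remark after it. $\square$

&nbsp;

**3.** We now fix a discrete parameter $\psi$ of $G_n$ over $k$. The *residual part* of $\mathcal A^2_\psi$ is the orthogonal complement of the cusp forms. All letters of forms with support $|\psi|$ are twists of self-dual representations by exponents in $\frac12\mathbb Z$.

**3.1 Lemma:** *If a word of $\phi\in\mathcal A^2_\psi$ begins with $\rho|\cdot|^{-y}$, then $(\rho,2y+1)\in\psi$.*

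*Proof:* One has $y>0$. Let $\phi'$ be a non-zero second coefficient of the component of type $\rho|\cdot|^{-y}$.

Suppose that $\phi'$ has a prefix of positive mean. By **1.5**, $\phi$ has a prefix $(\rho|\cdot|^{-y},\Delta)$, where $\Delta=\rho'[t,x]$ and $t+x\ge1$. Apply **1.5** to a first coefficient of $\phi$ with this support. The letters of the prefix are rearranged into segments of non-increasing means. The first segment is a prefix of a word of $\phi$, so all the means are negative.

The segment containing $\rho'|\cdot|^x$ must then contain $\rho'|\cdot|^{-x}$ and $\rho'|\cdot|^{-x-1}$. Neither letter belongs to $\Delta$, and only one other letter is available. This is a contradiction.

Hence, by **1.5**, the support of $\phi'$ is a sum of centred segments. This support is $|\psi|$ minus the two letters $\rho|\cdot|^{\pm y}$. By the count in **1.1**, $(\rho,2y+1)\in\psi$. $\square$

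**3.2** *Definition:* Let $(\rho,b)\in\psi$ with $b\ge2$. Put $y=\frac{b-1}2$, $d=d_\rho$ and $\mu=dy$. Let $\psi^-$ be obtained by replacing $(\rho,b)$ with $(\rho,b-2)$, or by deleting it if $b=2$. There are two cases.

*Case I:* $(\rho,b-2)\notin\psi$. Put $\psi_0=\psi^-$, $l=1$, $s_0=y$ and $\mathcal A_{\psi^-}=\mathcal A^2_{\psi^-}$.

*Case II:* $(\rho,b-2)\in\psi$. Let $\psi_0$ be $\psi$ with both blocks deleted, and put $l=b-1$ and $s_0=\frac12$. Let $\mathcal A_{\psi^-}$ be the space of values at $u=0$ of the Eisenstein series induced from $\tau(\rho,b-2)|\cdot|^u\otimes\mathcal A^2_{\psi_0}$. These series are holomorphic at $u=0$ by Langlands' theory. The space $\mathcal A_{\psi^-}$ is semisimple, being a quotient of a unitarily induced representation.

In both cases put $\tau=\tau(\rho,l)$, $m=ld$ and $P=P_m$. The segment $\Delta$ of $\tau|\cdot|^{s_0}$ is $\rho[y,y]$ in case I and $\rho[1-y,y]$ in case II. It has weight $\mu$, and
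$$|\psi|=|\psi_0|+\Delta+\Delta^\vee.$$
For $f\in I(\tau\otimes\mathcal A^2_{\psi_0})$, let $E^*(f)$ be the residue of $E(f,s)$ at $s_0$. Let $\mathcal R_{\rho,b}$ be the space of these residues.

**3.3 Proposition:** *(i) In the interleavings of **1.6**, a prefix has weight $\le\mu$. Equality holds only for the prefix $\Delta$ of the arrangement $(\Delta,C)$.*

*(ii) The series $E(f,s)$ has at most a simple pole at $s_0$, and $\mathcal R_{\rho,b}$ is contained in the residual part of $\mathcal A^2_\psi$.*

*Proof:* A prefix is made of an initial part of $\Delta$, an initial part of $\Delta^\vee$ and an initial part of $C$. The first has weight $\le0$ unless it is the whole of $\Delta$. The other two have negative weight unless they are empty. This proves (i). It also shows that a prefix of positive weight contains $\Delta$.

Let $\phi$ be a coefficient of the polar part. Suppose that one of its words begins with a segment of positive mean. This segment contains $\Delta$, so it is $\rho[t,x]$ with $x\ge y$ and $t+x>0$. Its weight is therefore at least $dx\ge\mu$. By (i) it comes from $f_s$, which has no pole.

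So, by **1.5**, no prefix of $\phi$ has positive mean. If $\phi$ were not square-integrable, **1.5** would show that $|\psi|$ contains a block twice. Hence $\phi\in\mathcal A^2_\psi$.

The Casimir operator acts on $E(f,s)$ by $c_0+c_1s^2$, with $c_1\ne0$. As $s_0\ne0$, a pole of order $\ge2$ would give a non-trivial Jordan block of this operator in $\mathcal A^2_\psi$, which is impossible. Finally, Eisenstein series are orthogonal to cusp forms. $\square$

**3.4** For a form $\phi$, let $c(\phi)$ be the component of its constant term along $P_d$ that has type $\rho|\cdot|^{-y}$ in the first variable. Let
$$N(y):I(\rho|\cdot|^y\otimes\mathcal A_{\psi^-})\longrightarrow I(\rho|\cdot|^{-y}\otimes\mathcal A_{\psi^-})$$
be the product of the local operators normalized by $\psi^-$. It is well defined by **2.3**. Consider the condition
$$L(\tfrac12,\rho\times\rho')\ne0\quad\text{for all }(\rho',b-1)\in\psi. \tag{$*$}$$

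**Proposition:** *If $(*)$ holds, then $c(\mathcal R_{\rho,b})$ is the image of $N(y)$. Otherwise $c(\mathcal R_{\rho,b})=0$.*

*Proof:* In **1.6**, the first letter of a word comes from $A$, from $B^\vee$ or from $C$. The first letter of $A$ has exponent $y$ or $1-y$, and neither equals $-y$. The first letter of $C$ is not $\rho|\cdot|^{-y}$ by **3.1**, because $(\rho,b)\notin\psi_0$. So only the summand in which $B^\vee$ comes first contributes to $c(E^*(f))$.

*Case I.* That summand is $M(s)f=r(s,\rho,\psi^-)N(s)f$. At $s=y$ the denominator of $r$ is finite and non-zero. The block $(\rho',b')$ contributes $L(\frac{b-b'}2,\rho\times\rho')$ to the numerator.

Exactly one factor has a pole, and this pole is simple. It is the factor of $(\rho,b-2)$ if $b\ge3$, and $L(2s,\rho,\Xi)$ if $b=2$. The only factors that can vanish are those in $(*)$. The assertion follows.

*Case II.* Put $s=\frac12+u$ and $\tau'=\tau(\rho,b-2)$. Taking a constant term embeds $\tau|\cdot|^s$ in $\tau'|\cdot|^u\times\rho|\cdot|^{y+u}$. Let $\tilde f$ be the image of $f$. The summand in question is $E'(M_3M_2\tilde f,u)$, where

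- $M_2$ changes $\rho|\cdot|^{y+u}$ into $\rho|\cdot|^{-y-u}$;
- $M_3$ moves this letter in front of $\tau'|\cdot|^u$;
- $E'$ is the Eisenstein series on $G_{n-d}$ that defines $\mathcal A_{\psi^-}$.

The normalized operators $N_2$ and $N_3$ are holomorphic at $u=0$, by **2.3** and **1.3**.

The global factor of $M_2$ is $r(y+u,\rho,\psi_0)$. It is holomorphic at $0$, since $\psi_0$ contains neither $(\rho,b)$ nor $(\rho,b-2)$. It is non-zero at $0$ exactly when $(*)$ holds. The global factor of $M_3$ is
$$L(1+2u,\rho\times\rho)\big/L(b-1+2u,\rho\times\rho),$$
which has a simple pole at $0$. Therefore
$$c(E^*(f))=\gamma\,E'(N_3N_2\tilde f,0),$$
where the constant $\gamma$ is non-zero exactly when $(*)$ holds.

Let $N_1:\rho|\cdot|^y\times\tau'\to\tau'\times\rho|\cdot|^y$ be the normalized operator. By the construction of Speh representations [MW1], its image is $\tau|\cdot|^{1/2}$. So the vectors $\tilde f$ fill the image of the operator induced from $N_1$.

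Now $N_3N_2N_1$ is the operator $N(y)$ for the inducing representation $I(\tau'\otimes\mathcal A^2_{\psi_0})$. It commutes with the map induced by $E'(\cdot,0)$, and $E'(\cdot,0)$ is onto $\mathcal A_{\psi^-}$. The assertion follows. $\square$

**3.5 Lemma:** *Let $\mathcal V\subset\mathcal A^2_\psi$ be a subrepresentation that contains a non-cuspidal form. Then there exist a block $(\rho,b)\in\psi$ with $b\ge2$, and a vector $f$, such that the orthogonal projection $\phi_1$ of $E^*(f)$ on $\mathcal V$ satisfies $c(\phi_1)\ne0$.*

*Proof:* Let $-\mu$ be the largest weight of a prefix of an element of $\mathcal V$, so that $\mu>0$. Let $m$ be the largest degree of a prefix of this weight. For $\phi\in\mathcal V$, let $\phi^\mu$ be the component of weight $-\mu$ of the constant term along $P_m$.

In a first coefficient of $\phi^\mu$, a proper prefix of degree $j$ has weight $\le-\mu<-\mu j/m$. In a second coefficient, every prefix has negative weight, by maximality of $m$. So $\phi^\mu$ is a polynomial in the central variable whose coefficients are square-integrable modulo the centre. The Casimir operator acts semisimply on $\mathcal V$ and on these coefficients. Since $\mu\ne0$, the polynomial is constant.

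Choose $\phi$ with $\phi^\mu\ne0$. Then $\phi^\mu$ has a non-zero component induced from a twisted Speh representation and from some $\mathcal A^2_{\psi_0}$. Let $\rho[-y,t]$ be the segment. Its weight is $-\mu$, so $t<y$.

Its first letter has weight $\le-\mu$, so the rest of the segment is empty or has weight $\ge0$. Thus the segment is $\rho[-y,-y]$ or $\rho[-y,y-1]$, and $\mu=d_\rho y$. Comparing supports as in **1.1**, we are in case I or case II of **3.2** for the block $(\rho,2y+1)$. The numbers $m$, $\mu$ and the parameter $\psi_0$ are those of **3.2**, and the segment is $\Delta^\vee$.

Choose $f$ with $\langle f,\phi^\mu\rangle\ne0$. Proposition **A.2** applies to every element of $\mathcal V$. Applied to $\phi$, it gives $\phi_1\ne0$. Applied to $\phi_1$, it gives
$$0\ne\langle E^*(f),\phi_1\rangle=C_P\,\langle f,\phi_1^\mu\rangle .$$
So $\phi_1$ has a word beginning with $\Delta^\vee$, and $c(\phi_1)\ne0$. $\square$

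**3.6 Theorem:** *Let $\psi$ be a discrete parameter of $G_n$ over a number field.*

*(i) The residual part of $\mathcal A^2_\psi$ is the sum of the spaces $\mathcal R_{\rho,b}$, for $(\rho,b)\in\psi$ with $b\ge2$.*

*(ii) An irreducible representation $\pi=\otimes\pi_v$ occurs in it if and only if there exist a block $(\rho,b)\in\psi$ with $b\ge2$, and an irreducible representation $\pi^-\subset\mathcal A_{\psi^-}$, with the following properties.*

*a) $L(\frac12,\rho\times\rho')\ne0$ for every $(\rho',b-1)\in\psi$.*

*b) For every place $v$, the representation $\pi_v$ is a subquotient of the image of*
$$N\big(\tfrac{b-1}2\big):\ \rho_v|\cdot|^{\frac{b-1}2}\rtimes\pi^-_v\longrightarrow\rho_v|\cdot|^{-\frac{b-1}2}\rtimes\pi_v^- .$$

*Proof:* (i) The spaces $\mathcal R_{\rho,b}$ are residual by **3.3**. Let $\mathcal V$ be the orthogonal complement of their sum in the residual part. Every $E^*(f)$ has zero projection on $\mathcal V$, so $\mathcal V=0$ by **3.5**.

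(ii) The space $\mathcal A_{\psi^-}$ is a direct sum of irreducible representations $\pi^-$. On the summand corresponding to $\pi^-$, the image of $N(y)$ is the restricted tensor product of the local images. So b) holds for some $\pi^-$ if and only if $\pi$ is a subquotient of the image of $N(y)$.

If a) and b) hold, then $\pi$ is a subquotient of $c(\mathcal R_{\rho,b})$ by **3.4**. As $\mathcal R_{\rho,b}$ is semisimple, $\pi$ occurs in it.

Conversely, suppose that $\pi$ occurs in the residual part. Apply **3.5** to the whole $\pi$-isotypic component $\mathcal V$ of $\mathcal A^2_\psi$. The projection on an isotypic component preserves every subrepresentation, so $\phi_1\in\mathcal R_{\rho,b}$. Since $c(\phi_1)\ne0$, the representation $\pi$ occurs in $c(\mathcal R_{\rho,b})$. By **3.4**, both a) and b) hold. $\square$

**3.7 Corollary:** *(i) Suppose that for every $(\rho,b)\in\psi$ with $b\ge2$ there is a block $(\rho',b-1)\in\psi$ with $L(\frac12,\rho\times\rho')=0$. Then $\mathcal A^2_\psi$ consists of cusp forms.*

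*(ii) Suppose that a) holds and that all the local images in b) are non-zero. Then these images are semisimple and unitary, at the archimedean places as well. Every irreducible constituent of their restricted tensor product occurs in the residual part of $\mathcal A^2_\psi$.*

*Proof:* Part (i) follows from **3.6** (ii). For (ii), the tensor product is a subrepresentation of $c(\mathcal R_{\rho,b})$ by **3.4**, and $\mathcal R_{\rho,b}$ is semisimple and unitary. $\square$

&nbsp;

**Annex A:** An inner product formula

**A.1** Let $G'$ be $G_n$ or a standard Levi subgroup. For a standard parabolic subgroup $Q=M_QN_Q$ of $G'$, let $\Lambda^{T,Q}$ be Arthur's truncation relative to $Q$. Let $H_Q$ be the height function with values in $\mathfrak a_Q^{G'}$, and let $1_Q$ be the characteristic function of the positive chamber of that space.

Let $\phi,\phi'$ be automorphic forms on $G'$ such that $\phi\overline{\phi'}$ is invariant under the connected split centre. Suppose that, along each proper $Q$, the sum of the real parts of an exponent of $\phi$ and an exponent of $\phi'$ is negative on the non-zero points of the closed positive chamber.

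Then $\langle\phi,\phi'\rangle$ converges absolutely [MW2, I.4.1]. For sufficiently regular $T$, with integration modulo that centre,
$$\langle\phi,\phi'\rangle=\sum_Q\int_{N_Q(\mathbb A)M_Q(k)\backslash G'(\mathbb A)}\Lambda^{T,Q}\phi(g)\;\overline{\phi'_Q(g)}\;1_Q(H_Q(g)-T)\,dg. \tag{3}$$
In this formula $\phi'_Q$ is the unnormalized constant term. Formula (3) is the convergent case of the regularized integrals of [JLR] and [Z, §4].

For $G'=G_n$, the chamber of $Q$ is spanned by vectors $\varpi_j$, one for each $P_j\supset Q$. The real part of an exponent on $\varpi_j$ is the weight of a prefix of degree $j$.

**A.2 Proposition:** *Keep the notation of **3.2**. Let $\phi\in\mathcal A^2_\psi$ be such that all its prefixes have weight $\le-\mu$. Suppose that the component $\phi^\mu$ of weight $-\mu$ of its constant term along $P$ has no polynomial factor and is square-integrable modulo the centre. Then*
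$$\langle E^*(f),\phi\rangle=C_P\,\langle f,\phi^\mu\rangle ,$$
*where $C_P>0$ depends only on $P$ and the measures.*

*Proof:* Let $s$ be real and slightly less than $s_0$. By **3.3** (i), all prefixes of $E(f,s)$ have weight $<\mu$, so (3) applies to $E(f,s)$ and $\phi$. Their inner product is zero, because their Casimir eigenvalues differ. We continue the right side of (3) in $s$ and compute its residue at $s_0$.

Write the constant term $E(f,s)_Q$ as $(f_s)_Q+E'_Q(s)$ if $Q\subset P$, and as $E'_Q(s)$ otherwise. By **3.3** (ii), $(s-s_0)E'_Q(s)$ is holomorphic near $s_0$, with value $E^*(f)_Q$ at $s_0$.

By **3.3** (i), all exponents of $E'_Q(s)\overline{\phi_Q}$ are negative on every $\varpi_j$, uniformly for $s$ near $s_0$. The integrals involving $E'_Q(s)$ therefore converge uniformly on a small circle around $s_0$. By Cauchy's formula, the sum of their residues is the right side of (3) for the pair $(E^*(f),\phi)$. This is $\langle E^*(f),\phi\rangle$.

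There remain the integrals involving $(f_s)_Q$, for $Q\subset P$. Their exponents are negative on $\varpi_j$ for $j\ne m$. On $\varpi_m$ they are negative at $s_0$, except for the terms coming from $\phi^\mu$, where the exponent is $m(s-s_0)$.

Integration along $\varpi_m$ thus gives a simple pole. Its residue is $-C_P$ times the integral over the image of the chamber in $\mathfrak a_Q/\mathbb R\varpi_m$. This image is the positive chamber of $Q\cap M_P$ in $M_P$.

Sum over $Q\subset P$, and apply (3) on $M_P$ to $f$ and $\phi^\mu$, both of which are square-integrable modulo the centre. This gives the residue $-C_P\langle f,\phi^\mu\rangle$. The total residue is zero, which proves the formula. $\square$

&nbsp;

**References**

[A] J. Arthur, *The endoscopic classification of representations*, AMS Colloq. Publ. 61, 2013.

[AGIKMS] H. Atobe, W. T. Gan, A. Ichino, T. Kaletha, A. Mínguez, S. W. Shin, *Local intertwining relations and co-tempered A-parameters of classical groups*, arXiv:2410.13504.

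[BL] J. Bernstein, E. Lapid, *On the meromorphic continuation of Eisenstein series*, J. Amer. Math. Soc. 37 (2024).

[DHO] M. De Martino, V. Heiermann, E. Opdam, *Residue distributions, iterated residues, and the spherical automorphic spectrum*, arXiv:2207.06773.

[F] J. Franke, *Harmonic analysis in weighted $L_2$-spaces*, Ann. Sci. ÉNS 31 (1998).

[H] V. Heiermann, *Local Langlands correspondence for classical groups and affine Hecke algebras*, Math. Z. 287 (2017).

[He] D. Hegde, *A simple construction of the automorphic residual spectrum*, arXiv:2608.19129.

[JLR] H. Jacquet, E. Lapid, J. Rogawski, *Periods of automorphic forms*, J. Amer. Math. Soc. 12 (1999).

[JS] H. Jacquet, J. Shalika, *On Euler products and the classification of automorphic representations I, II*, Amer. J. Math. 103 (1981).

[JZ] D. Jiang, L. Zhang, *Arthur parameters and cuspidal automorphic modules of classical groups*, Ann. of Math. 191 (2020).

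[Ka] K. Kato, *$p$-adic Hodge theory and values of zeta functions of modular forms*, Astérisque 295 (2004).

[Ki] H. Kim, *Residual spectrum of split classical groups; contribution from Borel subgroups*, Pacific J. Math. 199 (2001).

[KO] D. Kazhdan, A. Okounkov, *On the unramified Eisenstein spectrum*, arXiv:2203.03486.

[KS] H. Kim, F. Shahidi, *Functorial products for $GL_2\times GL_3$ and the symmetric cube for $GL_2$*, Ann. of Math. 155 (2002).

[LRS] W. Luo, Z. Rudnick, P. Sarnak, *On Selberg's eigenvalue conjecture*, Geom. Funct. Anal. 5 (1995).

[M1] C. Moeglin, *Orbites unipotentes et spectre discret non ramifié*, Compositio Math. 77 (1991).

[M2] C. Moeglin, *Conjectures sur le spectre résiduel*, J. Math. Soc. Japan 53 (2001).

[M3] C. Moeglin, *Formes automorphes de carré intégrable non cuspidales*, Manuscripta Math. 127 (2008).

[M4] C. Moeglin, *Holomorphie des opérateurs d'entrelacement normalisés à l'aide des paramètres d'Arthur*, Canad. J. Math. 62 (2010).

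[M5] C. Moeglin, *Image des opérateurs d'entrelacements normalisés et pôles des séries d'Eisenstein*, Adv. Math. 228 (2011); arXiv:0906.4421.

[MW1] C. Moeglin, J.-L. Waldspurger, *Le spectre résiduel de $GL(n)$*, Ann. Sci. ÉNS 22 (1989).

[MW2] C. Moeglin, J.-L. Waldspurger, *Spectral decomposition and Eisenstein series*, Cambridge Univ. Press, 1995.

[R] D. Rohrlich, *$L$-functions and division towers*, Math. Ann. 281 (1988).

[Sh] F. Shahidi, *On certain $L$-functions*, Amer. J. Math. 103 (1981).

[Z] M. Zydor, *Periods of automorphic forms over reductive subgroups*, Ann. Sci. ÉNS 55 (2022).
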